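\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfd}{\mathbf{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

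\begin{document}

\title[Failure of soliton resolution]{Failure of soliton resolution in the energy space for nonlinear Schr\"odinger equations on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing nonlinear Schr\"odinger equation on the line with any power $p>5$, and show that \emph{soliton resolution fails in the energy space}. For every $m>0$ we construct a forward global solution, bounded in $H^1$, which splits into one soliton, a free wave, and a third component of mass $m$. The third component is an Airy profile that follows the soliton and spreads at a rate $t^\alpha$ with $\alpha<\frac12$. It is neither localized nor scattering.

The same solutions exist arbitrarily close to an orbitally stable soliton of an explicit equation, although all perturbations of that soliton which are small in $H^{1,1}$ do resolve. The mechanism is radiation pressure. A slowly decaying free wave accelerates the soliton forever, and an accelerated soliton confines low frequency waves.
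\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of solutions to the focusing nonlinear Schr\"odinger equation
\begin{equation}
i\rd_tu+\rd_{xx}u+|u|^{p-1}u=0,\qquad u:[t_0,\infty)\times\R\to\C,\qquad p>5.\tag{NLS}\label{NLS}
\end{equation}
The equation is locally well-posed in $H^1$. It conserves mass, energy and momentum, and it is invariant under translations, phase rotations and Galilean boosts. For $\omega>0$, let $Q_\omega$ be the even positive decaying solution of $Q''-\omega Q+Q^p=0$, and put $Q=Q_1$. The \emph{solitons} are the images of $e^{i\omega t}Q_\omega$ under the symmetries.

In its energy space form, the \emph{soliton resolution conjecture} predicts that every forward global solution which is bounded in $H^1$ satisfies
\begin{equation}\label{eq:SR}
u(t)-\sum_{j=1}^Ne^{i\gamma_j(t)+i\xi_j(t)x}Q_{\omega_j}(x-x_j(t))-e^{it\rd_{xx}}u^*\to0\quad\text{as }t\to\infty
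\end{equation}
in $H^1$, or at least in $L^2$. A weaker version, the ``petite conjecture'', allows any localized functions in place of the solitons. See Soffer \cite{Soffer} and Tao \cite{Tao}. Tao proved the weaker version in dimensions $d\ge5$ for all powers between the mass-critical and energy-critical ones. On the line, that range of powers is $p>5$.

Let us recall what is known for Schr\"odinger equations in low dimensions. For the cubic equation on the line, resolution for generic weighted data follows from inverse scattering \cite{BJM}. K.~Kim, Kwon and Oh \cite{KKO} proved it for the equivariant self-dual Chern--Simons--Schr\"odinger equation. T.~Kim and Kwon \cite{KK} proved it without symmetry for the Calogero--Moser derivative NLS, by a method that does not use integrability. Both papers require global solutions to lie in $H^{1,1}=\{u\in H^1:xu\in L^2\}$. Kim and Kwon suggest that their method extends to non-integrable models, and they ask whether global $H^1$ solutions can have dynamics that $H^{1,1}$ solutions do not have. For their integrable model, resolution in the scaling-critical space is the subject of a recent preprint \cite{TZ}.

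Weights also appear in the perturbative theory on the line. Krieger and Schlag \cite{KS} proved \eqref{eq:SR} with $N=1$ for \eqref{NLS}, on a manifold of codimension one near $Q$ in a weighted space. For stable solitons without internal modes or threshold resonances, Collot and Germain \cite{CG} proved asymptotic stability with scattering in $H^{1,1}$, following Buslaev and Perelman \cite{BP}. Scattering results in $H^1$ are known when the soliton is pinned by a potential or by parity \cite{Mizumachi,Cuccagna}.

We show that for a soliton which is free to move, some decay assumption is necessary: both versions of the conjecture are false in $H^1(\R)$. Let $-\mu$ be the largest zero of the Airy function. Given $m>0$, define
\[
\Phi(z)\coloneqq c_m\operatorname{Ai}(z-\mu)\mathbf 1_{z>0},\qquad c_m>0,\qquad\|\Phi\|_{L^2}^2=m.
\]
For $\alpha\in(\frac13,\frac12)$, define
\begin{equation}\label{eq:path}
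\xi(t)\coloneqq-\frac{t^{1-3\alpha}}{3\alpha-1},\qquad X(t)\coloneqq-\frac{2t^{2-3\alpha}}{(3\alpha-1)(2-3\alpha)},
\end{equation}
so that $\dot X=2\xi$ and $\dot\xi=t^{-3\alpha}$. We call a family $\Sigma(t)\in L^2$ \emph{localized} if, for each $\sigma>0$, it is the sum of a family bounded in $L^1$ and a family of $L^2$ norm at most $\sigma$.

\begin{thm}[Failure of soliton resolution for \eqref{NLS}]\label{thm:main}
Let $p>5$, and let $\alpha<\frac12$ be sufficiently close to $\frac12$, depending on $p$. For every $m>0$ there exist a time $t_0$, a solution $u\in C([t_0,\infty);H^1)$ of \eqref{NLS}, a profile $u^*\in H^1$, and real functions $\gamma^*(t),\theta^*(t)$ such that, with $y=x-X(t)$,
\begin{equation}\label{eq:main}
u(t)-e^{i\xi(t)y}\Big(e^{i\gamma^*(t)}Q(y)+\frac{e^{i\theta^*(t)}}{t^{\alpha/2}}\Phi\Big(\frac y{t^\alpha}\Big)\Big)-e^{it\rd_{xx}}u^*\to0\text{ in }H^1
\end{equation}
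as $t\to\infty$. The solution has the following properties:
\begin{itemize}
\item (No resolution) For every $v\in L^2$ and every localized family $\Sigma(t)$,
\begin{equation}\label{eq:nores}
\liminf_{t\to\infty}\|u(t)-\Sigma(t)-e^{it\rd_{xx}}v\|_{L^2}\ge\sqrt m.
\end{equation}
\item (Proximity to the soliton) For all $t\ge t_0$,
\[
\inf_{\gamma\in\R}\|u(t)-e^{i\gamma}Q(\cdot-X(t))\|_{H^1}\le2\sqrt m.
\]
\item (Decay of the data) We have $\jp x^su(t_0)\in L^2$ for all $s<\frac{3\alpha-1}2$. In particular, any $s<\frac14$ can be reached.
\end{itemize}
\end{thm}

A finite sum of solitons with arbitrary time-dependent parameters is localized as long as the mass of each soliton stays bounded. So is any family that is precompact in $L^2$ up to translations and boosts. Thus \eqref{eq:SR} fails even along sequences of times, and even if breathers are admitted.

The solitons of \eqref{NLS} are unstable, but this is not the cause of the phenomenon. To see this, consider
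\begin{equation}
i\rd_tu+\rd_{xx}u+F_\delta(|u|^2)u=0,\qquad F_\delta(s)\coloneqq\frac{s^4}{\delta^6+s^3}-\delta s^4.\tag{NLS$_\delta$}\label{NLSd}
\end{equation}

\begin{thm}[Failure of soliton resolution near a stable soliton]\label{thm:stable}
Let $\delta>0$ be sufficiently small. Then all $H^1$ solutions of \eqref{NLSd} are global and bounded in $H^1$, and there is an orbitally stable soliton $e^{it}Q$ whose linearized operator has no nonzero eigenvalue and no threshold resonance. All conclusions of Theorem~\ref{thm:main} hold for \eqref{NLSd} and this $Q$.
\end{thm}

\noindent\textbf{Comments on Theorems~\ref{thm:main} and~\ref{thm:stable}.}

\emph{1. Novelty and mechanism.} To our knowledge, these are the first examples in which a bounded solution of an autonomous NLS on Euclidean space keeps a part of its mass that neither localizes nor scatters. A soliton without threshold resonance reflects very slow waves almost perfectly, so for such waves it is a Dirichlet wall. In the frame of an accelerating wall there is a linear potential, and wall and potential together have bound states. The lowest one is the Airy profile in \eqref{eq:main}, which we call the \emph{cloud}. An acceleration $t^{-3\alpha}$ produces a cloud of width $t^\alpha$, and the cloud adjusts adiabatically when $\alpha<\frac12$. When $\alpha>\frac13$ the acceleration is integrable, so the pressure of a wave of finite mass can supply it.

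\emph{2. $H^1$ versus $H^{1,1}$.} By \cite{CG}, all data close to $Q$ in $H^{1,1}$ give solutions of \eqref{NLSd} that resolve into a soliton and a free wave. Theorem~\ref{thm:stable} shows that this fails in every $H^1$ neighborhood of $Q$. For non-integrable equations, the question of Kim and Kwon therefore has an affirmative answer. We do not know what happens for weights $\jp x^s$ with $\frac14\le s<1$.

\emph{3. Scope.} The cloud tends to zero in $L^q$ for $q>2$, and the data are specially prepared. Hence we do not contradict versions of the conjecture that measure the remainder only in such norms, or that concern only generic data. We do not treat powers $p\le5$. The mechanism needs reflection, and we make no claim about integrable equations.

\emph{4. Related constructions.} Slowly spreading channels were found by Yafaev \cite{Yafaev} in linear long-range three-body scattering. Soffer and Wu \cite{SW} constructed self-similar weakly localized waves by means of time-dependent potentials. Here there is no external potential: the solution generates its own trap.

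\vspace{5bp}
\noindent\textbf{Outline of the proof.}

We solve backward from a large time $T$ and pass to the limit, as in \cite{Merle,CMM}. The approximate solution consists of the soliton, the cloud on its right, and a \emph{pushing wave} of amplitude $a(t)\approx t^{-3/4}$ arriving from the left. There are two difficulties.

First, $a$ is not integrable, so the energy method does not close by itself. Global Strichartz estimates are also unavailable, since the cloud violates them. We use local smoothing on time windows of length $t^{0.7}$, on which the acceleration is negligible, and join the windows by the energy estimate.

Second, a small error in the position of the soliton disturbs the cloud, which then pushes back on the soliton. Gronwall's inequality cannot control this loop. Instead we treat $a(t)$ as a \emph{control}, and choose it by a feedback law that keeps the soliton on the path \eqref{eq:path}. Since $a$ has to be encoded in the data at time $T$, the feedback law is a fixed point problem. We solve it by Schauder's theorem before estimating the solution, and then run a single bootstrap.

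\vspace{5bp}
\noindent\textbf{Organization of the paper.}

Section~\ref{sec:prelim} contains the linear theory. Section~\ref{sec:ansatz} constructs the cloud and the pushing wave. In Section~\ref{sec:uniform} we choose the control and prove uniform estimates. Section~\ref{sec:proof} concludes the proofs. The spectral analysis of \eqref{NLSd} is in Appendix~\ref{sec:app}.

\section{Notation and preliminaries}\label{sec:prelim}

We treat both equations at once, writing the nonlinearity as $f(u)=F(|u|^2)u$ and setting $p=9$ for \eqref{NLSd}. Then $f\in C^5$, and $|D^jf(u)|\lesssim|u|^{p-j}$ for $j\le3$ on bounded sets. We write $f'$ for the real differential of $f$.

We use $(u,v)_r=\Re\int u\bar v$ and the weighted norms
\[
\|v\|_\pm\coloneqq\|e^{\pm\jp y/10}v\|_{H^1}.
\]
The symbols $O_\pm(B)$ and $O_{H^1}(B)$ denote functions whose corresponding norm is $\lesssim B$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\chi_+\coloneqq(1-\chi)\mathbf 1_{y>0}$ and $M\coloneqq\|Q\|_{L^2}^2$.

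\subsection{Linearization}

Define
\[
L_\omega\coloneqq-\rd_{yy}+\omega-f'(Q_\omega),\qquad\calL\coloneqq-iL_1.
\]
We have $f'(Q)v=V_1v+V_2\bar v$, where $V_2=Q^2F'(Q^2)$ and $V_1=F(Q^2)+V_2$. These potentials and their derivatives are $O(e^{-4|y|})$. The space
\[
\calD^0_\omega\coloneqq\operatorname{span}_\R\{iQ_\omega,\ Q_\omega',\ \rd_\omega Q_\omega,\ iyQ_\omega\}
\]
is invariant under $-iL_\omega$. Generalized eigenfunctions of $\calL$ with wave number $k$ are given by solutions of
\begin{equation}\label{eq:Ek}
\varphi''+k^2\varphi+V_1\varphi+V_2\zeta=0,\qquad\zeta''-(2+k^2)\zeta+V_1\zeta+V_2\varphi=0.
\end{equation}

\begin{prop}[Spectral properties]\label{prop:spec}
The following hold for both equations.
\begin{enumerate}
\item We have $(\rd_\omega Q_\omega,Q_\omega)_r\ne0$ at $\omega=1$, and the generalized kernel of $\calL$ is $\calD_1^0$. For \eqref{NLSd} there is no other eigenvalue, and we set $\calD=\calD^0_1$. For \eqref{NLS} there are exactly two more, the simple eigenvalues $\pm\nu$ with $\nu>0$. We normalize their eigenfunctions by $(\calY^-,i\calY^+)_r=1$ and set $\calD=\calD_1^0+\R\calY^++\R\calY^-$. Elements of $\calD$ and their derivatives are $O(e^{-|y|/2})$.
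\item For $k=0$, \eqref{eq:Ek} has no nonzero bounded solution.
\item Let $P_c$ be the projection along $\calD$ onto $\{v:(v,iY)_r=0\text{ for all }Y\in\calD\}$. For $\omega$ near $1$,
\begin{equation}\label{eq:coer}
\|v\|_{H^1}^2\le C(L_\omega v,v)_r+C\|(1-P_c)v\|_{L^2}^2.
\end{equation}
\item We have $\|\jp y^{-1}e^{t\calL}P_cv\|_{L^\infty}\lesssim|t|^{-3/2}\|\jp yv\|_{L^1}$.
\end{enumerate}
\end{prop}

For \eqref{NLS}, (1) and (2) are proved in \cite[Section 9]{KS}, and (3) is the standard coercivity estimate used in \cite{CMM}. Estimate (4) is proved in \cite[Section 8]{KS} for matrix Schr\"odinger operators with smooth, even, exponentially decaying potentials that have no threshold resonance, no embedded eigenvalue, and no nonzero eigenvalue in the spectral gap. The case of \eqref{NLSd} is treated in Appendix~\ref{sec:app}.

\begin{lem}[Local smoothing]\label{lem:smooth}
If $\rd_tv=\calL v+\calF_1+\calF_2$ on a compact interval $I$, then, uniformly in $I$,
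\[
\|\jp y^{-2}P_cv\|_{L^2(I;H^1)}\lesssim\|v\|_{L^\infty(I;H^1)}+\|\calF_1\|_{L^1(I;H^1)}+\|\jp y^2\calF_2\|_{L^2(I;H^1)}.
\]
\end{lem}

\begin{proof}
Put $\varpi=\jp y^{-2}$. By (4) and the boundedness of $e^{t\calL}$ for $|t|\le1$,
\begin{equation}\label{eq:ls1}
\|\varpi e^{t\calL}P_c\varpi\|_{L^2\to L^2}\lesssim\jp t^{-3/2}.
\end{equation}
Given $v_0\in L^2$, solve the damped equation $\rd_t\tilde v=i(\rd_{yy}-1)\tilde v-\varpi^2\tilde v$ with $\tilde v(0)=v_0$. Then $2\int_0^\infty\|\varpi\tilde v\|_{L^2}^2\le\|v_0\|_{L^2}^2$, and
\[
e^{t\calL}P_cv_0=P_c\tilde v(t)+\int_0^te^{(t-s)\calL}P_c\big(if'(Q)+\varpi^2\big)\tilde v(s)\,ds.
\]
So \eqref{eq:ls1} and Young's inequality give
\begin{equation}\label{eq:ls2}
\|\varpi e^{t\calL}P_cv_0\|_{L^2((0,\infty);L^2)}\lesssim\|v_0\|_{L^2}.
\end{equation}
The operator $\calL$ commutes with $e^{t\calL}P_c$, and $\|\varpi v\|_{H^2}\lesssim\|\varpi\calL v\|_{L^2}+\|\varpi v\|_{L^2}$. Hence \eqref{eq:ls1} and \eqref{eq:ls2} also hold with $H^2_y$ in place of $L^2_y$, and by interpolation with $H^1_y$. The lemma follows from Duhamel's formula, using Minkowski's inequality for $\calF_1$ and Young's inequality for $\calF_2$.
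\end{proof}

\subsection{Radiation pressure}

The force that a perturbation $v$ exerts on the soliton will turn out to be
\[
\calP(v)\coloneqq-\int\big(V_1'|v|^2+V_2'\Re(v^2)\big)dy.
\]
The next lemma provides one wave that pushes to the left and one that pushes to the right.

\begin{lem}[Two generalized eigenfunctions]\label{lem:eigen}
There exist $\kappa\in(0,1)$ and solutions $(\varphi_j,\zeta_j)$ of \eqref{eq:Ek} with $k=k_j$, where $k_0=0$ and $k_1=\kappa$, such that the following hold.
\begin{enumerate}
\item We have $\varphi_0=y\chi_++\beta_0$ and $\varphi_1=\beta_+e^{i\kappa y}+\beta_-e^{-i\kappa y}$. The functions $\beta_0',\beta_\pm',\zeta_0,\zeta_1$ and their derivatives are $O(e^{-|y|})$.
\item For $A\in\C$ put $\Xi_j(A)\coloneqq A\varphi_j+\overline{A\zeta_j}$. Then $(\Xi_j(A),iY)_r=0$ for all $Y\in\calD$.
\item There are constants $C_0,C_1\in\C$ such that
\[
\calP(\Xi_0(A))=-|A|^2+\Re(C_0A^2),\qquad\calP(\Xi_1(A))=|A|^2+\Re(C_1A^2).
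\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $0\le k\le1$, and consider solutions of \eqref{eq:Ek} whose Cauchy data at $y=0$ have norm one. By Gronwall's inequality they are $O(e^{2|y|})$, uniformly in $k$. The potential terms in \eqref{eq:Ek} are therefore $O(e^{-2|y|})$. Thus $\zeta$ equals $(2+k^2-\rd_{yy})^{-1}(V_1\zeta+V_2\varphi)=O(e^{-|y|})$ plus a combination of $e^{\pm\sqrt{2+k^2}y}$. Also $(\varphi'-ik\varphi)e^{iky}$ has derivative $O(e^{-2|y|})$, so it has limits $\rho_\pm$ at $\pm\infty$.

The solution space has dimension four. Hence for each $k$ there is a normalized solution with $\zeta=O(e^{-|y|})$ and $\rho_+=0$. For $k=0$ it has $\rho_-\ne0$, since otherwise it would be bounded. The same holds for all small $k>0$. Indeed, if $\rho_-=0$ along a sequence $k\to0$, a subsequence converges to a normalized solution with $k=0$, $\varphi'=O(e^{-2|y|})$ and $\zeta=O(e^{-|y|})$, contrary to Proposition~\ref{prop:spec}(2). Fix such a small $k=\kappa$. After reflecting the first solution and multiplying by constants, we have
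\[
(\rho_-,\rho_+)=(0,1)\text{ for }j=0,\qquad(\rho_-,\rho_+)=(1,0)\text{ for }j=1.
\]
This gives (1), with $\beta_\pm=\frac12(\varphi_1\pm\varphi_1'/(i\kappa))e^{\mp i\kappa y}$.

The function $v(t)=\Xi_j(Ae^{-i(1+k_j^2)t})$ solves $\rd_tv=\calL v$, so $\frac d{dt}(v,iY)_r=-(v,i\calL Y)_r$. The pairings with a basis of $\calD$ thus solve a linear system with real eigenvalues. They are also combinations of $e^{\pm i(1+k_j^2)t}$, so they vanish. This is (2).

For (3), note that $\Im(\bar\varphi\varphi'+\bar\zeta\zeta')$ is constant in $y$. Define
\begin{align*}
\Pi\coloneqq{}&|\varphi'|^2+k^2|\varphi|^2+|\zeta'|^2-(2+k^2)|\zeta|^2-2k\Im(\bar\varphi\varphi'+\bar\zeta\zeta')\\
&+V_1(|\varphi|^2+|\zeta|^2)+2V_2\Re(\varphi\bar\zeta).
\end{align*}
By \eqref{eq:Ek}, $\Pi'=V_1'(|\varphi|^2+|\zeta|^2)+2V_2'\Re(\varphi\bar\zeta)$. Moreover $\Pi(\pm\infty)=|\rho_\pm|^2$. The coefficient of $|A|^2$ in $\calP(\Xi_j(A))$ is $-\int\Pi'=|\rho_-|^2-|\rho_+|^2$.
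\end{proof}

\section{The cloud and the pushing wave}\label{sec:ansatz}

From now on,
\[
\alpha=\tfrac12-\eps,\qquad\ell(t)\coloneqq t^\alpha,\qquad g(t)\coloneqq\dot\xi(t)=\ell^{-3}.
\]
We first take $\eps$ small depending on $p$, and then $t_0$ large. Implicit constants may depend on $f,m,\eps$, but not on $t_0$, nor on the time $T$ and the control $c$ introduced below. We write $A\lessapprox t^\sigma$ if $A\lesssim t^{\sigma+C\eps}$ with $C$ depending only on $p$. Decimal exponents are not optimized.

We work in the accelerated frame. Put
\[
u(t,x)=(\calT U)(t,x)\coloneqq e^{i\xi(t)y+i\int_1^t\xi^2}U(t,y),\qquad y=x-X(t).
\]
Then $(i\rd_t+\rd_{xx})\calT=\calT\bfD$, and the equation becomes
\begin{equation}\label{eq:U}
\bfD U+f(U)=0,\qquad\bfD\coloneqq i\rd_t+\rd_{yy}-g(t)y.
\end{equation}

\begin{lem}[The cloud]\label{lem:cloud}
There is a function $\psi(t,y)$, defined for $t\ge1$ and $y\ge0$, such that $\psi(t,0)=0$ and
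\begin{align}
|\rd_y^j\psi|&\lesssim\ell^{-\frac12-j}e^{-y/\ell}&&(j\le3),\label{eq:psi1}\\
|\rd_y^j(\bfD\psi+f(\psi))|&\lesssim\ell^{-\frac72}e^{-y/\ell}&&(j\le1).\label{eq:psi2}
\end{align}
Its slope $b(t)\coloneqq\rd_y\psi(t,0)$ satisfies $|b|\lesssim\ell^{-3/2}$ and $|\dot b|\lesssim\ell^{-7/2}$. With $\vartheta(t)=\mu t^{2\eps}/(2\eps)$, we have $\psi-\ell^{-1/2}e^{-i\vartheta}\Phi(\cdot/\ell)\to0$ in $H^1(0,\infty)$.
\end{lem}

\begin{proof}
This is an adiabatic expansion to high order. Consider first \eqref{NLS}. Write $\psi=\ell^{-1/2}e^{-i\vartheta}\Psi(t,z)$ with $z=y/\ell$. Put $\Lambda=\frac12+z\rd_z$ and $\eps'=\frac{p-1}2\alpha-1>0$. Then $\bfD\psi+f(\psi)=\ell^{-5/2}e^{-i\vartheta}\mathcal Z(\Psi)$, where
\[
\mathcal Z(\Psi)=(\rd_{zz}-z+\mu)\Psi+t^{-2\eps}\big(it\rd_t\Psi-i\alpha\Lambda\Psi+t^{-\eps'}f(\Psi)\big).
\]
Note that $(\rd_{zz}-z+\mu)\Phi=0$, $\Phi>0$ on $(0,\infty)$, $\Phi'(0+)>0$, and $\Phi'/\Phi\sim-\sqrt z$ at infinity.

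Let $\mathcal A^n$ be the algebra of functions in $C^n([0,\infty))$ whose derivatives of order at most $n$ are polynomially bounded. It contains $\Phi^{p-1}$ and $z\Phi'/\Phi$ for $n\le3$. If $v\in\mathcal A^2$ and $\int\Phi^2v=0$, then $(\rd_{zz}-z+\mu)(\Phi h)=-\Phi v$ is solved by
\begin{equation}\label{eq:invert}
h(0)=0,\qquad h'(z)=\Phi^{-2}\int_z^\infty\Phi^2v=-\Phi^{-2}\int_0^z\Phi^2v.
\end{equation}
The second formula shows that $h'$ is $C^2$ up to $z=0$. The first formula and $h''=-2(\Phi'/\Phi)h'-v$ give polynomial bounds. So $h\in\mathcal A^3$.

Let $\Gamma=\{2\eps n+\eps'n':n,n'=0,1,2,\dots\}$, a locally finite set. We seek $\Psi=\Phi(1+\Upsilon)$, where $\Upsilon$ is a finite sum of terms $t^{-\sigma}h_\sigma(z)$ with $0<\sigma\in\Gamma$, and each $h_\sigma$ is a constant or of the form \eqref{eq:invert}. For $n\ge p$, the Taylor remainder of order $n$ of $f(1+\Upsilon)$ at $\Upsilon=0$ is $O(|\Upsilon|^{n+1})$ on all of $\C$, and its differential is $O(|\Upsilon|^n)$. Hence $\mathcal Z(\Psi)$ is a finite sum of terms $t^{-2\eps-\sigma}\Phi v_\sigma$, with $\sigma\in\Gamma$ and $v_\sigma\in\mathcal A^2$, plus a remainder which is $O(t^{-1}e^{-z})$ together with its $z$-derivative.

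Start from $\Upsilon=0$. Let $\sigma$ be the least exponent with $v_\sigma\ne0$, and add $Ct^{-\sigma}+t^{-2\eps-\sigma}h$ to $\Upsilon$. No lower order term appears, and the coefficient of $t^{-2\eps-\sigma}$ becomes
\[
(\rd_{zz}-z+\mu)(\Phi h)+\Phi v_\sigma-iC(\sigma+\alpha\Lambda)\Phi.
\]
Since $\int\Phi\Lambda\Phi=0$, we can make this vanish by \eqref{eq:invert} provided that $\int\Phi^2v_\sigma=iC\sigma m$. For $\sigma>0$ this determines $C$. For $\sigma=0$ we have $\Phi v_0=-i\alpha\Lambda\Phi$, and we take $C=0$. After finitely many steps, $\mathcal Z(\Psi)$ and $\rd_z\mathcal Z(\Psi)$ are $O(t^{-1}e^{-z})$. All claims follow.

For \eqref{NLSd} we omit the nonlinear term from $\mathcal Z$. Since $p=9$, the term $f(\psi)$ then satisfies the bound in \eqref{eq:psi2} by itself.
\end{proof}

By Lemma~\ref{lem:eigen}, the cloud pushes the soliton with force $-|b|^2$, whereas the path \eqref{eq:path} requires a total force $Mg$. The pushing wave has to make up the difference. For $T>t_0$, define the set of \emph{controls}
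\[
\calK_T\coloneqq\big\{c\in\operatorname{Lip}([t_0,\infty);\R):|c|\le\tfrac12g,\ |\dot c|\le t^{-\frac12}g,\ c=0\text{ on }[T,\infty)\big\}.
\]
It is convex, and compact in the uniform norm. For $c\in\calK_T$ define $a\ge0$ by
\begin{equation}\label{eq:a}
a^2=Mg+|b|^2+Mc\quad\text{for }t\ge t_0,
\end{equation}
and by $a(t)=a(t_0)\max(2t/t_0-1,0)$ for $t\le t_0$. Then, for $t\ge t_0/2$,
\begin{equation}\label{eq:abound}
|a|\lesssim\ell^{-\frac32}\lessapprox t^{-\frac34},\qquad|\dot a|\lessapprox t^{-\frac54}.
\end{equation}

Let $\calW(t,s)$ be the unitary propagator of $\bfD h=0$. Fix $\varsigma\in C_c^\infty((\frac\kappa2,2\kappa))$ with $\varsigma(\kappa)=\kappa/\pi$, and define
\[
\phi^\pm(y)\coloneqq\int\varsigma(\pm k)e^{iky}dk,\qquad h^\pm(t)\coloneqq\int_{t_0/2}^\infty a(s)e^{-i\kappa^2s}\calW(t,s)\phi^\pm ds.
\]

\begin{lem}[The pushing wave]\label{lem:push}
We have $\calT h^\pm=e^{it\rd_{xx}}v^\pm$, where $v^\pm$ has Fourier support in $\pm[\frac\kappa3,3\kappa]$. The linear maps $a\mapsto v^\pm$ are bounded on $L^2$. For some $n$ and all $t\ge t_0$,
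\begin{gather}
\big|\rd_y^j\big(h^\pm-a(t)e^{-i\kappa^2t\pm i\kappa y}\big)\big|\lessapprox t^{-\frac54}\jp y^n\qquad(j\le2),\label{eq:h1}\\
\|h^\pm\|_{H^1(|y|\le\sqrt t)}\lessapprox t^{-\frac12},\qquad\|h^\pm\|_{W^{1,10}\cap W^{1,\infty}}\lessapprox t^{-\frac3{10}}.\label{eq:h2}
\end{gather}
\end{lem}

\begin{proof}
We have
\begin{equation}\label{eq:prop}
\calW(t,s)e^{iky}=\exp\Big(i(k-\xi(t)+\xi(s))y-i\int_s^t(k-\xi(s')+\xi(s))^2ds'\Big),
\end{equation}
and we may assume $|\xi|\le\kappa/10$ on $[t_0/2,\infty)$. Let $\phi$ be any Schwartz function with Fourier support in $\pm[\frac\kappa2,2\kappa]$. Van der Corput's lemma gives $\|\calW(t,s)\phi\|_{L^\infty}\lesssim\jp{t-s}^{-1/2}$. Integration by parts in $k$ gives, for all $j$ and $n$,
\begin{equation}\label{eq:nonstat}
|\rd_y^j\calW(t,s)\phi(y)|\lesssim(1+|y|+|t-s|)^{-n}\quad\text{unless }\tfrac\kappa2|t-s|\le|y|\le5\kappa|t-s|.
\end{equation}
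In particular $|\langle\calW(t,s)\phi,\phi\rangle_{L^2}|\lesssim\jp{t-s}^{-2}$. Expanding the square and using Schur's test, we get
\begin{equation}\label{eq:TT}
\Big\|\int A(s)\calW(t,s)\phi\,ds\Big\|_{L^2}\lesssim\|A\|_{L^2}.
\end{equation}
This proves the assertions on $v^\pm$.

For \eqref{eq:h1}, the times $|s-t|\ge t^\eps$ contribute $O(t^{-2}\jp y^n)$ by \eqref{eq:nonstat}, if $n$ is large. For $|s-t|\le t^\eps$ we replace $a(s)$ by $a(t)$ and $\calW(t,s)$ by $e^{i(t-s)\rd_{yy}}$. The error is acceptable by \eqref{eq:abound} and \eqref{eq:prop}. We then extend the integral to all $s\in\R$ and use
\[
\int_\R e^{i\kappa^2s}e^{is\rd_{yy}}\phi^\pm ds=\frac\pi\kappa\varsigma(\kappa)e^{\pm i\kappa y}=e^{\pm i\kappa y}.
\]
For the first bound in \eqref{eq:h2}, use \eqref{eq:TT} when $|s-t|\le3\sqrt t/\kappa$, and \eqref{eq:nonstat} otherwise.

For the second bound, split $a=\sum a_N$ smoothly into dyadic pieces supported where $s\sim N$. Let $h_N$ be the corresponding part of $h^\pm$. By \eqref{eq:TT}, $\|h_N\|_{L^2}\lessapprox N^{-1/4}$. The operator $J(t)=-i\rd_y+\xi(t)\mp\kappa$ satisfies $J(t)\calW(t,s)=\calW(t,s)J(s)$. We can write $J(s)\phi^\pm=\xi(s)\phi^\pm+(\rd_{yy}+\kappa^2)\phi$ with $\phi$ as above, and
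\[
e^{-i\kappa^2s}\calW(t,s)(\rd_{yy}+\kappa^2-g(s)y)\phi=i\rd_s\big(e^{-i\kappa^2s}\calW(t,s)\phi\big).
\]
Integrating by parts in $s$ and using \eqref{eq:TT}, we obtain
\[
\|Jh_N\|_{L^2}\lesssim\|\dot a_N\|_{L^2}+\|(|\xi|+g)a_N\|_{L^2}\lessapprox N^{-\frac34}.
\]
Hence $\|h_N\|_{L^\infty}\lesssim\|h_N\|_{L^2}^{1/2}\|Jh_N\|_{L^2}^{1/2}\lessapprox N^{-1/2}$. For $N\le t^{2/3}$ we use instead $\|h_N\|_{L^\infty}\lesssim t^{-1/2}\|a_N\|_{L^1}\lessapprox t^{-1/2}N^{1/4}$. Interpolation with the $L^2$ bound yields
\[
\|h^\pm\|_{L^{10}}\lessapprox\sum_{N\le t^{2/3}}t^{-\frac25}N^{\frac3{20}}+\sum_{N>t^{2/3}}N^{-\frac9{20}+C\eps}\lessapprox t^{-\frac3{10}}.
\]
Bernstein's inequality completes the proof.
\end{proof}

We now glue these waves to the soliton. For parameters $(\omega,\gamma,\eta,q)$, write
\[
S\coloneqq e^{i\gamma+i\eta(y-q)}Q_\omega(y-q),\qquad v^\flat(y)\coloneqq e^{-i\gamma-i\eta y}v(y+q).
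\]
Put $B_0=b$, $B_1=ae^{-i\kappa^2t}$ and $A_j=e^{-i\gamma}B_j$. Define
\begin{equation}\label{eq:R}
R\coloneqq\chi_+\psi+b\,\chi(y/\ell)\beta_0+\beta_+h^++\beta_-h^-+e^{2i\gamma}\sum_{j=0,1}\overline{B_j\zeta_j}.
\end{equation}

\begin{prop}[Approximate radiation]\label{prop:ansatz}
Let $c\in\calK_T$, and suppose that the parameters are $C^1$ functions of $t$ with
\begin{equation}\label{eq:parhyp}
|\omega-1|+|\eta|+|q|+|\dot\gamma-1|\lesssim t^{-0.43}.
\end{equation}
Then $\|R\|_{W^{1,\infty}}\lesssim\ell^{-1/2}$, and
\begin{gather}
R^\flat=\Xi_0(A_0)+\Xi_1(A_1)+O_-(t^{-1.17}),\label{eq:Rloc}\\
\bfD R+f'(S)R+f(R)=\calE_1+\calE_2,\quad\|\calE_1\|_{H^1}\lesssim\ell^{-3},\quad\|\calE_2\|_+\lesssim t^{-1.17}.\label{eq:Req}
\end{gather}
The bound on $\dot\gamma$ is needed only for \eqref{eq:Req}.
\end{prop}

\begin{proof}
The first bound follows from \eqref{eq:psi1} and \eqref{eq:h2}. By Taylor's formula,
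\begin{equation}\label{eq:taylor}
|\rd_y^j(\psi-by)|\lesssim\ell^{-\frac52}\jp y^2\lessapprox t^{-\frac54}\jp y^2\qquad(j\le2).
\end{equation}
With \eqref{eq:h1}, this gives
\begin{equation}\label{eq:Rloc0}
R=e^{i\gamma}(\Xi_0(A_0)+\Xi_1(A_1))+O_-(t^{-1.17}).
\end{equation}
Since $\ell^{-3/2}t^{-0.43}\lesssim t^{-1.17}$, \eqref{eq:Rloc} follows.

Next we apply $\bfD$ to each term of \eqref{eq:R}, using $\bfD(\beta h)=\beta\bfD h+2\beta'\rd_yh+\beta''h$. From Lemmas~\ref{lem:cloud} and~\ref{lem:push}, \eqref{eq:taylor} and \eqref{eq:parhyp}, we get
\begin{align*}
\bfD(\chi_+\psi)&=b\,(y\chi_+)''-\chi_+f(\psi)+O_{H^1}(\ell^{-3})+O_+(t^{-1.17}),\\
\bfD\big(b\chi(y/\ell)\beta_0\big)&=b\,\beta_0''+O_{H^1}(\ell^{-3}),\\
\bfD(\beta_+h^++\beta_-h^-)&=B_1(\varphi_1''+\kappa^2\varphi_1)+O_+(t^{-1.17}),\\
\bfD\big(e^{2i\gamma}\overline{B_j\zeta_j}\big)&=e^{2i\gamma}\overline{B_j(\zeta_j''-(2+k_j^2)\zeta_j)}+O_+(t^{-1.17}).
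\end{align*}
In the second line, apart from exponentially small tails, the error is $O(\ell^{-7/2})$ pointwise and is supported in $|y|\le2\ell$. By \eqref{eq:Ek}, the main linear terms add up to
\[
-f'(e^{i\gamma}Q)\,e^{i\gamma}(\Xi_0(A_0)+\Xi_1(A_1)).
\]
By \eqref{eq:Rloc0} and \eqref{eq:parhyp}, this equals $-f'(S)R+O_+(t^{-1.17})$.

It remains to estimate $f(R)-\chi_+f(\psi)$. The function $f(\chi_+\psi)-\chi_+f(\psi)$ is supported in $[1,2]$ and is $O_{H^1}(\ell^{-3p/2})$. Write $R=\chi_+\psi+\tilde R$ and $|v|_1=|v|+|\rd_yv|$. Then
\[
|f(R)-f(\chi_+\psi)|_1\lesssim|\chi_+\psi|_1^{p-1}|\tilde R|_1+|\tilde R|_1^p.
\]
The function $\tilde R$ is bounded in $H^1$ and satisfies both bounds in \eqref{eq:h2}. Also $|\psi|_1\lesssim e^{-t^\eps}$ for $y\ge\sqrt t$. So the $L^2$ norm of the right side is $\lessapprox t^{-(p+1)/4}+t^{-3p/10}$. Since $p>5$ and $\eps$ is small, this is $O(\ell^{-3})$.
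\end{proof}

\section{Decomposition and uniform estimates}\label{sec:uniform}

We write this section for \eqref{NLS}. For \eqref{NLSd}, one deletes everything that involves $\calY^\pm$.

\subsection{Decomposition}

For a small $\eta_0\in(0,1)$, consider the closed subset of $H^1$
\[
\calO\coloneqq\big\{U\in H^1:\min_\gamma\|U-e^{i\gamma}Q\|_{L^\infty}\le\eta_0\big\}.
\]
The form $(\cdot,i\,\cdot)_r$ is nondegenerate on $\calD^0_1$ by Proposition~\ref{prop:spec}(1). By the implicit function theorem in $L^\infty$, each $U\in\calO$ therefore has a decomposition
\begin{equation}\label{eq:orth}
U=S+r,\qquad(r^\flat,iY)_r=0\text{ for all }Y\in\calD^0_\omega.
\end{equation}
It is unique, with $\gamma$ taken modulo $2\pi$, among those for which $(\omega-1,\eta,q)$ and $\|r\|_{L^\infty}$ are small. The parameters depend smoothly on $U$, and they are $C^1$ in time along solutions of \eqref{eq:U} in $\calO$. Define $\bfd=(d_0,d_1,d_2,d_3)$ by
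\[
d_0=\dot\omega,\qquad d_1=\dot\eta+g,\qquad d_2=\dot q-2\eta,\qquad d_3=\dot\gamma-\omega-\eta\dot q+\eta^2+gq.
\]
With $\calN(v)=f(Q_\omega+v)-f(Q_\omega)-f'(Q_\omega)v$, equation \eqref{eq:U} reads
\begin{equation}\label{eq:r}
i\rd_tr^\flat-L_\omega r^\flat+\calN(r^\flat)=-id_0\rd_\omega Q_\omega+(d_1y+id_2\rd_y+d_3)(Q_\omega+r^\flat).
\end{equation}

Pair \eqref{eq:r} with the four basis vectors $Y$ of $\calD_\omega^0$. By \eqref{eq:orth} we have $(L_\omega r^\flat,Y)_r=0$ and $(i\rd_tr^\flat,Y)_r=d_0(r^\flat,i\rd_\omega Y)_r$. We obtain an invertible linear system for $\bfd$. It shows that $\bfd$ is a continuous function of $U\in\calO$, and that
\begin{equation}\label{eq:d}
|\bfd|\lesssim\|r\|_-^2.
\end{equation}
For $Y=Q_\omega'$ we can say more. At $\omega=1$ we have $(yQ,Q')_r=-M/2$, and the quadratic part of $(\calN(v),Q')_r$ is $-\frac12\calP(v)$. Hence
\begin{equation}\label{eq:force}
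Md_1=\calP(r^\flat)+O\big((|\omega-1|+\|r\|_-)\|r\|_-^2\big).
\end{equation}
Finally, let $\lambda_\pm\coloneqq(r^\flat,i\calY^\pm)_r$. From \eqref{eq:r},
\begin{equation}\label{eq:lambda}
\dot\lambda_\pm\pm\nu\lambda_\pm=\calG_\pm(U),\qquad|\calG_\pm(U)|\lesssim(|\omega-1|+\|r\|_-)\|r\|_-,
\end{equation}
where $\calG_\pm$ are continuous on $\calO$. By Tietze's theorem, we extend $\eta$, $q$ and $\calG_+$ to continuous functions on all of $H^1$.

\subsection{Choice of the control}

Modify $F(s)$ for $s\ge(\|Q\|_{L^\infty}+1)^2$, smoothly, so that it is constant for large $s$. This does not affect solutions in $\calO$. The modified equation \eqref{eq:U} has a global continuous flow on $H^1$.

Fix $T>t_0$. For $c\in\calK_T$ and $\lambda\in\R$, let $U$ be the solution of the modified equation with
\begin{equation}\label{eq:final}
U(T)=Q+P_cR(T)+\lambda\calY^-,
\end{equation}
where $R(T)$ is given by \eqref{eq:R} with $\gamma=0$. Define the \emph{feedback}
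\[
\mathfrak f(t)\coloneqq\frac{2\eta(U(t))}{\tau}-\frac{q(U(t))}{2\tau^2},\qquad\tau(t)\coloneqq t^{0.54}.
\]
Write $[x]_B=\max(-B,\min(x,B))$, and set
\[
\tilde c(t)\coloneqq\int_t^Ts^{-\frac12}e^{-2(\sqrt s-\sqrt t)}[\mathfrak f(s)]_{g(s)/2}\,ds,\qquad
\tilde\lambda(t)\coloneqq\int_{t_0}^te^{-\nu(t-s)}[\calG_+(U(s))]_{s^{-0.9}}\,ds
\]
for $t\le T$, with $\tilde c=0$ for $t\ge T$. Since $g$ decreases, $|\tilde c|\le g/2$. Also $\tilde c-t^{1/2}\rd_t\tilde c=[\mathfrak f]_{g/2}$ on $[t_0,T]$. Hence $\tilde c\in\calK_T$. Moreover $|\tilde\lambda(t)|\le C_*t^{-0.9}$, with $C_*$ depending only on $\nu$.

Thus $(c,\lambda)\mapsto(\tilde c,\tilde\lambda(T))$ maps the compact convex set $\calK_T\times[-C_*T^{-0.9},C_*T^{-0.9}]$ to itself. It is continuous by Lemma~\ref{lem:push} and the continuity of the flow. By Schauder's theorem it has a fixed point. We fix one, and show that the truncations are never active along the corresponding solution. As long as $U(t)\in\calO$, we write
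\[
w\coloneqq r-R=U-S-R.
\]
We also put $K(t)\coloneqq t^{-\frac12+4\eps}$ and $I_t\coloneqq[t,\min(t+t^{0.7},T)]$.

\begin{prop}[Uniform estimates]\label{prop:boot}
For all $t\in[t_0,T]$ we have $U(t)\in\calO$, and the following hold:
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} (Remainder) $\|w(t)\|_{H^1}\le K(t)$.
\item\label{H2} (Local decay) $\int_{I_t}\|w\|_-^2\le t^\eps K(t)^2$.
\item\label{H3} (Parameters) $|\omega-1|+|\eta|+|q|\le t^{-0.43}$.
\item\label{H4} (Feedback) $|\mathfrak f|\le g/2$.
\end{enumerate}
\end{prop}

\subsection{Proof of the uniform estimates}

\begin{proof}[Proof of Proposition~\ref{prop:boot}]
By \eqref{eq:final}, at time $T$ we have $(\omega,\gamma,\eta,q)=(1,0,0,0)$, $\lambda_+=\lambda$ and $\lambda_-=0$. By \eqref{eq:Rloc} and Lemma~\ref{lem:eigen}(2), $\|w(T)\|_{H^1}\lesssim T^{-0.9}$. Assume that the conclusions hold on some interval $[t_*,T]$. Then $\|U-e^{i\gamma}Q\|_{L^\infty}\lesssim\ell^{-1/2}$, so $U$ stays in the interior of $\calO$. By continuity, it suffices to improve \ref{H1}--\ref{H4} on $[t_*,T]$ by a factor $\frac12$. Below, all time intervals are intersected with $[t_*,T]$.

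\textbf{Step 1.} (First consequences) By \eqref{eq:Rloc}, $\|r\|_-\lesssim\ell^{-3/2}+\|w\|_-\lesssim K$. So \eqref{eq:d} gives
\begin{equation}\label{eq:d2}
|\bfd|\lesssim\|r\|_-^2\lesssim\ell^{-3}+\|w\|_-^2.
\end{equation}
In particular \eqref{eq:parhyp} holds. Covering $[t,2t]$ by $O(t^{0.3})$ windows and using \ref{H2}, we get
\begin{equation}\label{eq:ints}
\int_t^{2t}\|w\|_-^2\lessapprox t^{-0.7},\qquad\int_{I_t}|\bfd|\lessapprox t^{-0.8},\qquad|\omega-1|\le\int_t^T|\bfd|\lessapprox t^{-\frac12}.
\end{equation}

The expression $\calN(v)-f(v)$ vanishes when $Q_\omega$ is replaced by $0$, and it vanishes to second order at $v=0$. Since $f\in C^3$, Taylor's formula gives $\|\calN(r^\flat)-f(r^\flat)\|_+\lesssim\|r\|_-^2$. Also
\[
\|f(R+w)-f(R)\|_{H^1}\lesssim\ell^{-\frac{p-1}2}K\lesssim\ell^{-3}.
\]
Subtracting \eqref{eq:Req}, written in the frame of $S$, from \eqref{eq:r}, we find
\begin{gather}
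i\rd_tw^\flat-L_\omega w^\flat=(d_1y+id_2\rd_y+d_3)w^\flat+\calF_1+\calF_2,\label{eq:w}\\
\|\calF_1\|_{H^1}\lesssim\ell^{-3},\qquad\|\calF_2\|_+\lesssim t^{-1.17}+K\|w\|_-.\label{eq:F}
\end{gather}

\textbf{Step 2.} (Discrete modes) By \eqref{eq:lambda}, $|\calG_\pm|\lesssim t^{-0.43}K$, so $|\calG_\pm|\le t^{-0.9}$. Integrating backward from $\lambda_-(T)=0$ gives $|\lambda_-|\lesssim t^{-0.9}$. The functions $\lambda_+$ and $\tilde\lambda$ solve the same equation on $[t_*,T]$, and they agree at $T$ by the fixed point property. Hence $|\lambda_+|=|\tilde\lambda|\lesssim t^{-0.9}$. Combining this with \eqref{eq:orth}, \ref{H3}, \eqref{eq:Rloc} and Lemma~\ref{lem:eigen}(2), we obtain
\begin{equation}\label{eq:disc}
\|(1-P_c)w^\flat\|_{H^1}\lesssim t^{-0.9}.
\end{equation}

\textbf{Step 3.} (Energy estimate) The commutators of $L_\omega$ with $iy$, $\rd_y$ and $i$, as well as $\rd_\omega L_\omega$, define bounded forms on $H^1$. So \eqref{eq:w} and \eqref{eq:F} give
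\[
\Big|\frac d{dt}(L_\omega w^\flat,w^\flat)_r\Big|\lesssim|\bfd|K^2+\ell^{-3}K+t^{-1.17}\|w\|_-+K\|w\|_-^2.
\]
To justify this, note that $\calT w$ solves a linear Schr\"odinger equation with smooth localized potentials, and approximate its data and source in $H^1$ by $H^2$ functions.

By \eqref{eq:ints}, the integrals over $[t,2t]$ of the first, third and fourth terms are $\lessapprox t^{-1.5}$, $t^{-1.02}$ and $t^{-1.2}$, respectively. The integral of the second is $\lesssim t^{-\eps}K^2$. We sum over dyadic intervals and use \eqref{eq:coer} and \eqref{eq:disc}. This gives $\|w(t)\|_{H^1}^2\lesssim t^{-\eps}K(t)^2$, which improves \ref{H1}.

\textbf{Step 4.} (Local smoothing on a window) Fix $t$. The function $\calT S$ is a modulated soliton with momentum parameter $\bar\xi=\xi+\eta$ and center $\bar X=X+q$. If $\bar\gamma$ denotes its phase at the center, then
\[
\dot\omega=d_0,\qquad\dot{\bar\xi}=d_1,\qquad\dot{\bar X}=2\bar\xi+d_2,\qquad\dot{\bar\gamma}=\omega+\bar\xi^2+\bar\xi d_2+d_3.
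\]
Consider the exact soliton that has the same parameters at time $t$. On $I_t$, the two sets of parameters differ by
\[
O\Big((1+|I_t|)\int_{I_t}|\bfd|\Big)=O(t^{-0.09}).
\]
Write $\calT w$ in the rest frame of the exact soliton and remove its phase. Then rescale space by $\omega(t)^{1/2}$ and time by $\omega(t)$, so that its frequency becomes $1$. The resulting function $v$ satisfies
\[
\rd_sv=\calL v+\mathcal Vv+\calF_1'+\calF_2'.
\]
Here $\calF_j'$ are the transforms of $-i\calF_j/\omega(t)$. The operator $\mathcal V$ is a real-linear multiplication operator whose coefficients and their derivatives are $O(t^{-0.09}e^{-|y|})$.

The functions $v$ and $w^\flat$ differ by a translation, a boost, a phase rotation and a dilation, each of size $O(t^{-0.09})$. So \eqref{eq:disc} gives $\|(1-P_c)v\|_{H^1}\lesssim t^{-0.9}+t^{-0.09}\|w\|_-$. By Lemma~\ref{lem:smooth} and \eqref{eq:F}, the quantity $Z=(\int_{I_t}\|w\|_-^2)^{1/2}$ satisfies
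\[
Z\lesssim K+t^{0.7}\ell^{-3}+t^{0.35}(t^{-1.17}+t^{-0.9})+(t^{-0.09}+K)Z.
\]
Thus $Z\lesssim K(t)$, which improves \ref{H2}.

\textbf{Step 5.} (The averaged force) Call $J=[t,t']$ a \emph{short interval} if $t'-t\le\tau(t)$. We claim that, for all short intervals,
\begin{equation}\label{eq:avg}
\Big|\int_J(\dot\eta-\mathfrak f)\Big|\lessapprox t^{-0.98},\qquad\int_J|\bfd|\lessapprox t^{-0.96}.
\end{equation}
By \eqref{eq:d2} and \ref{H2}, $\int_J\|r\|_-^2\lessapprox t^{-0.96}$, which gives the second bound. By \eqref{eq:force} and \eqref{eq:Rloc},
\begin{align*}
Md_1={}&\calP\big(\Xi_0(A_0)+\Xi_1(A_1)\big)\\
&+O\big(\ell^{-\frac32}\|w\|_-+\|w\|_-^2+\ell^{-\frac32}t^{-1.17}+t^{-0.43}\|r\|_-^2\big).
\end{align*}
The integral over $J$ of the first error is $\lessapprox t^{-3/4}\tau^{1/2}t^{-1/2}=t^{-0.98}$, and the other errors contribute less.

By Lemma~\ref{lem:eigen}(3), the main term equals $a^2-|b|^2$ plus the real part of a fixed linear combination of $A_0^2$, $A_1^2$, $A_0A_1$ and $A_0\bar A_1$. We have
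\[
\dot A_j=-i(1+k_j^2)A_j+O(t^{-1.17}).
\]
So each of these four products oscillates at a fixed nonzero frequency, and its integral over $J$ is $O(\ell^{-3}+\tau\ell^{-3/2}t^{-1.17})=O(t^{-1})$. Since $d_1=\dot\eta+g$ and $a^2-|b|^2=M(g+c)$, we have shown that $|\int_J(\dot\eta-c)|\lessapprox t^{-0.98}$.

Finally, the fixed point property and \ref{H4} give $c-\mathfrak f=t^{1/2}\dot c$. Integrating by parts, we get $|\int_J(c-\mathfrak f)|\lesssim t^{1/2}g\lessapprox t^{-1}$. This proves \eqref{eq:avg}.

\textbf{Step 6.} (The closed loop) We use the following observation. Suppose that $\dot x=x/\tau+e$ and $x(T)=0$, and that $|\int_Je|\le t^{-\sigma}$ for all short intervals $J=[t,t']$, where $\sigma\ge0$. Then $|x(t)|\lesssim t^{-\sigma}$. Indeed,
\[
x(t)=-\int_t^T\exp\Big(-\int_t^s\tau^{-1}\Big)e(s)\,ds.
\]
Cut $[t,T]$ into consecutive short intervals of maximal length. On the $n$-th one the kernel is monotone and $O(e^{-n/2})$. The second mean value theorem then gives the bound.

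Now put $x=\eta-q/(2\tau)$. By the definitions of $\mathfrak f$ and $d_2$,
\[
\dot x=\frac x\tau+(\dot\eta-\mathfrak f)-\frac{d_2}{2\tau}+\frac{\dot\tau q}{2\tau^2},\qquad\dot q=\frac q\tau+2x+d_2.
\]
By \eqref{eq:avg} and \ref{H3}, the first equation gives $|x|\lessapprox t^{-0.98}$. The second then gives $|q|\lessapprox t^{-0.44}$. Consequently $|\eta|\lessapprox t^{-0.98}$ and $|\mathfrak f|\lessapprox t^{-1.52}$. In view of \eqref{eq:ints} and $g\ge t^{-3/2}$, this improves \ref{H3} and \ref{H4}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:stable}}\label{sec:proof}

The statements on global existence, stability and the spectrum in Theorem~\ref{thm:stable} are proved in Appendix~\ref{sec:app}. The rest of the proof is the same for both theorems.

\textbf{Step 1.} \emph{Passage to the limit.}

Take $T_n\to\infty$. Let $U_n$, $a_n$, $\gamma_n$, $R_n$ be given by Proposition~\ref{prop:boot}. Since $U_n(t)\in\calO$, the function $u_n=\calT U_n$ solves the original equation on $[t_0,T_n]$. By \ref{H1} and \ref{H3},
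\[
\|U_n-e^{i\gamma_n}Q-R_n\|_{H^1}\lesssim t^{-0.43}.
\]
Along a subsequence, $a_n\to a$ and $e^{i\gamma_n}\to e^{i\gamma}$ locally uniformly, by the Arzel\`a--Ascoli theorem. By \eqref{eq:abound}, $a_n\to a$ also in $L^2$. Hence $R_n(t)\to R(t)$ in $H^1$, where $R$ is defined by \eqref{eq:R} from $a$ and $\gamma$.

The functions $u_n$ are bounded in $L^\infty H^1$, and $\rd_tu_n$ is bounded in $L^\infty H^{-1}$. A further subsequence therefore converges locally uniformly in $(t,x)$, and weakly in $H^1$ for each $t$, to a solution $u=\calT U\in L^\infty([t_0,\infty);H^1)$. Since $f(u)\in L^\infty H^1$, Duhamel's formula shows that $u$ is continuous in $H^1$. By weak lower semicontinuity,
\begin{equation}\label{eq:limit}
\|U(t)-e^{i\gamma(t)}Q-R(t)\|_{H^1}\lesssim t^{-0.43}\quad\text{for all }t\ge t_0.
\end{equation}

\textbf{Step 2.} \emph{Asymptotics and proximity.}

By Lemma~\ref{lem:cloud},
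\[
R-\ell^{-\frac12}e^{-i\vartheta}\Phi(\cdot/\ell)-\beta_+h^+-\beta_-h^-\to0\quad\text{in }H^1.
\]
By the Fourier support of $v^\pm$, the $H^1$ norm of $e^{it\rd_{xx}}v^\pm$ outside $\{\pm x\ge\kappa t/2\}$ tends to zero. Since $X(t)=o(t)$, it follows that
\[
\calT(\beta_+h^++\beta_-h^-)-e^{it\rd_{xx}}u^*\to0\text{ in }H^1,\qquad u^*\coloneqq\beta_+(+\infty)v^++\beta_-(-\infty)v^-.
\]
With \eqref{eq:limit}, this proves \eqref{eq:main}. Moreover $\|h^\pm\|_{H^1}\lesssim\|a\|_{L^2}\lessapprox t_0^{-1/4}$. So $\sup_{t\ge t_0}\|R(t)\|_{H^1}\le\sqrt m+o(1)$ as $t_0\to\infty$. Since $\xi\to0$, the proximity statement holds for large $t_0$.

\textbf{Step 3.} \emph{No resolution.}

Let $\mathcal C(t)$ be the term containing $\Phi$ in \eqref{eq:main}. Then
\[
\|\mathcal C\|_{L^2}^2=m,\qquad\|\mathcal C\|_{L^\infty}\lesssim t^{-\alpha/2},\qquad\|\mathcal C\|_{L^1}\lesssim t^{\alpha/2}.
\]
The first two facts give $(\Sigma(t),\mathcal C(t))_r\to0$ for every localized family, and in particular for the soliton in \eqref{eq:main}. The third fact and the dispersive estimate give $(e^{it\rd_{xx}}v,\mathcal C(t))_r\to0$ for $v\in L^1\cap L^2$, and by density for all $v\in L^2$. Therefore
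\[
\big(u(t)-\Sigma(t)-e^{it\rd_{xx}}v,\ \mathcal C(t)\big)_r\to m,
\]
and the Cauchy--Schwarz inequality gives \eqref{eq:nores}.

\textbf{Step 4.} \emph{Decay of the data.}

Put $s_*=\frac{3\alpha-1}2$ and let $\rho$ be large. We work with $u_n$ for $T_n\ge\rho$, and drop the index $n$. Consider the region $t_0\le t\le\rho/20$, $|x|\ge\rho$. There $|y|\ge\rho/2$ and $\ell\le\sqrt\rho$. In the definition of $h^\pm$, use \eqref{eq:nonstat} for $s\le\rho/20$ and \eqref{eq:TT} for $s\ge\rho/20$. This gives
\[
\|\calT R(t)\|_{L^2(|x|\ge\rho)}\lesssim\|a\|_{L^2(\rho/20,\infty)}+\rho^{-2}\lesssim\rho^{-s_*}.
\]
In this region, $S$, $\bfD S$ and $\bfD R$ are $O(\rho^{-2})$ in $L^2$, because $\bfD h^\pm=0$ and all other terms decay exponentially in $|y|/\ell$. So $\bfD w=-f(R+w)+O_{L^2}(\rho^{-2})$ there. The quantity $Z(t)=\|(1-\chi(x/\rho))\calT w(t)\|_{L^2}$ therefore satisfies
\[
|\dot Z|\lesssim\rho^{-1}K+\rho^{-2}+\ell^{-\frac{p-1}2}(Z+\rho^{-s_*}),\qquad Z(\rho/20)\le K(\rho/20).
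\]
Since $\ell^{-(p-1)/2}$ is integrable, Gronwall's inequality gives $Z(t_0)\lesssim\rho^{-s_*}$. Thus $\|u_n(t_0)\|_{L^2(|x|\ge2\rho)}\lesssim\rho^{-s_*}$. We let $n\to\infty$ and sum over dyadic $\rho$ to obtain $\jp x^su(t_0)\in L^2$ for all $s<s_*$. \qed

\appendix

\section{A stable soliton}\label{sec:app}

We prove the first part of Theorem~\ref{thm:stable}, and Proposition~\ref{prop:spec} for \eqref{NLSd}. The approach is that of Martel \cite{Martel} and Rialland \cite{Rialland} for perturbations of the cubic equation, and rests on a conjugation identity that goes back to \cite{CGNT}.

Since $F=F_\delta$ is bounded above, mass and energy control the $H^1$ norm. So all solutions are global and bounded. Write
\[
F(s)=s-\delta s^4+F_1(s),\qquad|F_1|+|sF_1'|\lesssim\min(s,\delta^2)\le\delta^{\frac32}s^{\frac14},
\]
where implicit constants are now independent of $\delta$. Let $G(s)=\frac1s\int_0^sF$. Then $G=\frac s2+O(\delta)$, uniformly on $(0,3]$ and in $C^1([1,3])$. Hence $(Q_\omega')^2=Q_\omega^2(\omega-G(Q_\omega^2))$ defines a smooth family of even positive solitons for $\omega$ near $1$. As $\delta\to0$, we have $Q\to\sqrt2\operatorname{sech}y$ locally uniformly, and $Q\lesssim e^{-|y|/2}$.

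Let $L_\pm=-\rd_{yy}+1-V_1\mp V_2$, $\varrho=Q'/Q$ and $\mathsf S=\rd_y-\varrho$. With $F,F',G$ evaluated at $Q^2$, set
\[
\mathsf M_\pm=-\rd_{yy}+1+\mathsf a_\pm,\qquad\mathsf a_+=F-2G,\qquad\mathsf a_-=5F-6G-2Q^2F'.
\]
Then
\begin{equation}\label{eq:conj}
\mathsf S^2L_+L_-=\mathsf M_+\mathsf M_-\mathsf S^2.
\end{equation}
Indeed, $\varrho^2=1-G$, $\varrho'=G-F$ and $\varrho''=-2\varrho(\varrho'+V_2)$. Direct expansion then gives $L_-=\mathsf S^*\mathsf S$, $\mathsf M_+=\mathsf S\mathsf S^*$ and $\mathsf SL_+\mathsf S^*=\mathsf S^*\mathsf M_-\mathsf S$, which imply \eqref{eq:conj}.

The cubic term does not contribute to $\mathsf a_\pm$, and
\[
\mathsf a_+=-\tfrac35\delta Q^8+O(\delta^{\frac32}Q^{\frac12}),\qquad\mathsf a_-=\tfrac{21}5\delta Q^8+O(\delta^{\frac32}Q^{\frac12}).
\]
So $\mathsf a=\frac12(\mathsf a_++\mathsf a_-)$ and $\mathsf b=\frac12(\mathsf a_+-\mathsf a_-)$ satisfy
\begin{equation}\label{eq:weak}
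|\mathsf a|+|\mathsf b|\lesssim\delta e^{-|y|/4},\qquad\int\mathsf a\gtrsim\delta.
\end{equation}
In particular $\mathsf M_\pm\ge\frac12$.

\emph{Absence of eigenvalues and resonances.} A nonzero eigenvalue of $\calL$ gives a nonzero solution $Y\in H^\infty$ of $L_+L_-Y=\Omega^2Y$ with $\Omega\ne0$. A nonzero bounded solution of \eqref{eq:Ek} with $k=0$ gives a nonzero solution $Y=\varphi-\zeta$ with $\Omega=1$, bounded with all its derivatives. The kernel of $\mathsf S^2$ is $\operatorname{span}\{Q,yQ\}$, on which $L_+L_-$ vanishes. So in both cases $W=\mathsf S^2Y\ne0$, and $\mathsf M_+\mathsf M_-W=\Omega^2W$. Since $\mathsf M_\pm$ are positive, we may take $\Omega>0$. The functions $Z_\pm=\Omega^{-1}\mathsf M_-W\pm W$ solve
\begin{equation}\label{eq:Z}
(-\rd_{yy}+1\mp\Omega+\mathsf a)Z_\pm+\mathsf bZ_\mp=0.
\end{equation}
We show that $Z_\pm=0$, which is a contradiction.

Suppose that $\Omega\le1$. Multiply \eqref{eq:Z} by $\bar Z_\pm$, integrate and add. This is legitimate also for bounded solutions with $\Omega=1$, since then $Z_+'$ and $Z_-$ decay exponentially. We get
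\[
\|Z_+'\|_{L^2}^2+\int\mathsf a|Z_+|^2+\tfrac12\|Z_-\|_{L^2}^2\lesssim\int\mathsf b^2|Z_+|^2.
\]
Inserting $|Z_+(y)-Z_+(0)|\le|y|^{1/2}\|Z_+'\|_{L^2}$ and \eqref{eq:weak}, we obtain
\[
\|Z_+'\|_{L^2}^2+\delta|Z_+(0)|^2+\|Z_-\|_{L^2}^2\lesssim\delta|Z_+(0)|\|Z_+'\|_{L^2}+\delta\|Z_+'\|_{L^2}^2+\delta^2|Z_+(0)|^2.
\]
For small $\delta$ this forces $Z_\pm=0$.

Suppose that $\Omega=1+k^2>1$. Since $Z_+\in H^2$, for $y\ge0$ we have
\[
Z_+(y)=\int_y^\infty\frac{\sin k(y'-y)}k(\mathsf aZ_++\mathsf bZ_-)(y')\,dy',
\]
and there is a similar formula for $y\le0$. The kernel is bounded by $|y'|$. Together with the equation for $Z_-$, this gives $\|Z_\pm\|_{L^\infty}\lesssim\delta(\|Z_+\|_{L^\infty}+\|Z_-\|_{L^\infty})$, uniformly in $k$. Again $Z_\pm=0$.

\emph{Stability.} Suppose that $(\rd_\omega Q_\omega,Q_\omega)_r=0$ at $\omega=1$. Then $L_-Y=\rd_\omega Q_\omega$ has a solution $Y\in H^\infty$, and $L_+L_-Y=-Q$. By \eqref{eq:conj}, $\mathsf S^2Y=0$. But then $L_+L_-Y=0$, a contradiction. If the pairing were negative, $\calL$ would have a positive eigenvalue \cite{GSS}, which we have excluded. So it is positive. This is the classical condition under which $Q$ is orbitally stable, the generalized kernel is $\calD_1^0$, and \eqref{eq:coer} holds \cite{Weinstein,GSS}. We have verified (1)--(3) of Proposition~\ref{prop:spec}, and (4) now follows from \cite{KS}. \qed

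\end{document}
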